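\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\w}{\boldsymbol w}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathbf G}
\newcommand{\Gin}{\mathrm{Gin}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Bulk Universality for Sparse Directed Inhomogeneous Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
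\maketitle

\begin{abstract}
We determine the local eigenvalue statistics in the bulk of the spectrum of the directed Chung--Lu random graph on $n$ vertices. We assume that the average degree exceeds a fixed power of $\log n$ and that the connection probabilities are polylogarithmically small. The weights may be unbounded. After rescaling by the density of the inhomogeneous circular law, the eigenvalues near a non-real point converge to the complex Ginibre process, and those near a real point converge to the real Ginibre process. The result covers the directed Erd\H{o}s--R\'enyi graph. The proof removes a few rows of the shifted adjacency matrix and studies how the kernel of the remaining rows moves with the spectral parameter.

\par\bigskip\noindent
{\it MSC 2020:} 60B20, 05C80, 60G55.
\par\smallskip\noindent
{\it Keywords:} non-Hermitian random matrices, directed random graphs, bulk universality, Ginibre ensemble.
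\end{abstract}

\section{Introduction}

The spectrum of a large random graph can be examined at two scales. Globally, one asks for the limit of the empirical spectral distribution, which depends on the model. Locally, one asks how neighbouring eigenvalues are arranged, and the answer is expected to depend only on the symmetries of the matrix. For sparse undirected Erd\H{o}s--R\'enyi graphs, universality of this kind in the bulk goes back to \cite{EKYY,HLY}.

For directed graphs the global picture is now well developed. The circular law holds for the Erd\H{o}s--R\'enyi digraph whenever the average degree diverges \cite{BR,RT}. At bounded degree, a limit law exists \cite{SSS} and its outer radius is known \cite{CZ}. The oriented Kesten--McKay law for regular digraphs was proved in \cite{HH}. For the directed Chung--Lu model with bounded weights, Hazra and Passuello \cite{HP} obtained an inhomogeneous circular law down to average degrees $s_n\gg\log^2n$, under a pairing condition on the weights in the sparser range. They also described the outlier.

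Much less is known locally. For dense non-Hermitian matrices, universality was first proved under four matching moments \cite{TV}. That condition was removed at the edge in \cite{CES21}, and in the bulk in \cite{MO} for complex entries and in \cite{DY,Os24} for real entries. Two results on sparse matrices are closest to ours. He \cite{He} proved \emph{edge} universality for Erd\H{o}s--R\'enyi digraphs of degree at least $n^{\varepsilon}$. Osman \cite{Os25} proved \emph{bulk} universality for matrices with centered \emph{complex} entries and at least $n^{\varepsilon}$ nonzero entries per row. At logarithmic degree, eigenvector delocalization was recently obtained in \cite{AT}. We are not aware of an earlier bulk universality result for the adjacency matrix of the Erd\H{o}s--R\'enyi digraph at any sparse degree scale.

This paper proves bulk universality for the directed Chung--Lu model. It goes beyond \cite{Os25} in three respects. The degree may be polylogarithmic. The entries are the real, non-centered entries of an adjacency matrix, and both real and non-real points of the spectrum are treated. Finally, the variances are inhomogeneous, and power-law weights, a direction raised in \cite{HP}, are allowed. The exponent of the logarithm is large, and bounded degrees are not covered.

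The proofs in \cite{MO,DY,Os24,Os25} start from exact formulas for correlation functions. Ours is geometric. If $k$ rows of the shifted matrix are removed, the kernel of the remaining rows is a holomorphic curve of $k$-dimensional subspaces. We show that this curve has asymptotically constant speed, and that its motion is shared among many directions. These two facts determine the curve, and hence the law of the zeros of the determinant once the missing rows are put back.\\

\paragraph*{\bf Outline}
Section~\ref{sec:results} contains the model, the results and a discussion of the method. Section~\ref{sec:flow} proves the resolvent estimates. Section~\ref{sec:det} treats curves of subspaces and Gaussian determinants. Section~\ref{sec:gauss} proves universality in the presence of a small Gaussian component, and Section~\ref{sec:sparse} removes that component.\\

\paragraph*{\bf Notation}
We write $\ell=\log n$ and $\langle f\rangle=n^{-1}\sum_{i\le n}f_i$. The operator norm is $\|\cdot\|$, the Hilbert--Schmidt norm is $\|\cdot\|_2$, and $M^\dagger$ is the pseudo-inverse of $M$. A standard Gaussian matrix over $\R$ or $\C$ has independent centered Gaussian entries with $\E|\xi|^2=1$, rotation invariant in the complex case. An event holds with very high probability (w.v.h.p.) if its complement has probability at most $\exp(-\ell^{\theta})$ for some $\theta>1$. Positive constants $c,C$ may depend on the constant $c_0$ below and on a fixed radius $\rho$. Exponents of $\ell$ are absolute constants.

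\section{Models and Results}\label{sec:results}

\subsection{Directed Chung--Lu model}
Let $(w_i^+,w_i^-)_{i\le n}$ be positive weights with $\sum_iw_i^+=\sum_iw_i^-=\w$. The adjacency matrix $A_n$ has independent Bernoulli entries with parameters
\[
p_{ij}=\frac{s_nw_i^+w_j^-}{\w},\qquad 1\le i,j\le n .
\]
We fix a small constant $c_0>0$.

\begin{assumption}[Weights]\label{ass:w}
We have $w_i^\pm\ge c_0$ for all $i$, and $\w\le n/c_0$.
\end{assumption}

\begin{assumption}[Sparsity]\label{ass:s}
We have $s_n\ge\ell^{\xi}$ and $\max_{i,j}p_{ij}\le\ell^{-\xi}$.
\end{assumption}

Set $d_i=(\w/(nw_i^+w_i^-))^{1/2}$ and define the \emph{bulk}
\[
\mathcal B_n=\big\{z\in\C:\ |z|\le 1/c_0,\ \ \langle(c_0^2+|z|^2d^2)^{-1}\rangle\ge1\big\}.
\]
For $z\in\mathcal B_n$, let $m_*\in[c_0,1]$ solve $\langle(m_*^2+|z|^2d^2)^{-1}\rangle=1$, and put
\begin{equation}\label{eq:abg}
\alpha=\Big\langle\frac1{(m_*^2+|z|^2d^2)^2}\Big\rangle,\qquad
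\beta=\Big\langle\frac{d^2}{(m_*^2+|z|^2d^2)^2}\Big\rangle,\qquad
\gamma_n(z)=\frac\beta\alpha .
\end{equation}
Note that $m_*^2\alpha+|z|^2\beta=1$. By Assumption~\ref{ass:w}, all $d_i$ are at most $C$ and half of them are at least $c$. Hence $\alpha,\beta,\gamma_n\in[c,C]$ on $\mathcal B_n$.

\subsubsection{Bulk universality}
For $\mathbb F\in\{\R,\C\}$, the unscaled eigenvalues of an $N\times N$ standard Gaussian matrix over $\mathbb F$ converge in distribution, as $N\to\infty$, to a point process $\Gin_{\mathbb F}$ on $\C$. The process $\Gin_\C$ is determinantal with kernel $\pi^{-1}\exp(\zeta\bar\zeta'-|\zeta|^2/2-|\zeta'|^2/2)$ \cite{Gin}. The process $\Gin_\R$ is Pfaffian and has points on the real line \cite{BS}.

\begin{theorem}[Bulk universality]\label{thm:main}
There is an absolute constant $\xi$ for which the following holds. Suppose that Assumptions~\ref{ass:w} and~\ref{ass:s} hold, let $z_n\in\mathcal B_n$, and set
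\[
\Theta_n=\sum_{j=1}^n\delta_{\zeta_j},\qquad 
\zeta_j=\sqrt{n\gamma_n(z_n)}\,\Big(\frac{\lambda_j(A_n)}{\sqrt{s_n}}-z_n\Big).
\]
\begin{enumerate}[label=(\roman*)]
\item If $|{\rm Im}\,z_n|\ge c_0$, then $\Theta_n$ converges in distribution to $\Gin_\C$.
\item If $z_n\in\R$, then $\Theta_n$ converges in distribution to $\Gin_\R$.
\end{enumerate}
The convergence is with respect to the vague topology.
\end{theorem}

\begin{remark}
Differentiating the equation for $m_*$ gives $\gamma_n=\partial(1-m_*^2)/\partial|z|^2$. So $\gamma_n/\pi$ is the density of the radial law that gives mass $1-m_*(r)^2$ to the disk of radius $r$. When the weights are bounded and their profile converges, this law converges to the inhomogeneous circular law of \cite{HP}. Indeed, with $t=1-m_*^2$, the equation for $m_*$ reads $r^2=t/\mathcal S(t-1)$, where $\mathcal S$ is the $S$-transform of the distribution of $d^{-2}$.
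\end{remark}

The proof also bounds the least singular value, optimally up to logarithms.

\begin{corollary}\label{cor:lsv}
In both cases of Theorem~\ref{thm:main}, with probability tending to one, the least singular value of $z_n-A_n/\sqrt{s_n}$ is at least $n^{-1}\ell^{-A}$, where $A$ is an absolute constant.
\end{corollary}

\subsection{Examples}

\begin{example}[Erd\H{o}s--R\'enyi digraph]
Let $w_i^\pm=1$ and $\ell^\xi/n\le p\le\ell^{-\xi}$. Then $m_*^2=1-|z|^2$ and $\gamma_n=1$. Theorem~\ref{thm:main} applies to $A_n/\sqrt{np}$ at every fixed point of the open unit disk.
\end{example}

\begin{example}[Power-law weights]
Let $0<\theta<1$ and $\ell^\xi\le s_n\le n\ell^{-2\xi}$. Take $w_i^+=\min\{(n/i)^\theta,(n/s_n)^{1/2}\ell^{-\xi}\}$, and let $w^-$ be any rearrangement of $w^+$. Both assumptions hold. Thus every degree exponent $1+1/\theta>2$ is allowed, with a cutoff that keeps the connection probabilities small.
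\end{example}

\subsection{Methods and discussion}

\subsubsection*{The kernel curve}
Let $M(\zeta)$ be the shifted and normalized adjacency matrix in the local coordinate $\zeta$. For a matrix with $k$ rows removed, $\partial_\zeta\partial_{\bar\zeta}\log\det MM^*$ is the squared speed of the curve $\ker M(\zeta)$. We estimate a regularized version of this quantity while the edges of the graph are revealed in continuous time and the regularization decreases. This is the method of characteristics; see \cite{HL,SW,CES24}, and \cite{HK} for a Bernoulli flow on undirected graphs.

A curve of constant speed is rigid, by an argument in the spirit of Calabi \cite{Cal}. Adding back $k$ Gaussian rows then produces a Gaussian determinant of the kind studied by Krishnapur \cite{Kr}.

\subsubsection*{Gaussian rows}
The rows of $M$ are neither Gaussian nor centered. We replace the last polylogarithmic number of steps of the flow, counted in units of $1/n$, by Brownian motion. We then remove $k$ linear combinations of rows for which everything except the Brownian part is negligible. The replacement is justified by a Lindeberg argument for log-determinants, as in \cite{TV}. Subharmonicity takes the place of an a priori bound on the least singular value.

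\subsubsection*{Open points}
\begin{itemize}
\item We have not optimized $\xi$. We expect the theorem to hold whenever $s_n\to\infty$, and at bounded degree with the density of the law of \cite{SSS} in place of $\gamma_n/\pi$. Our proof uses that single edges have a small effect, and does not reach these regimes.
\item We prove convergence in distribution, not convergence of correlation functions. Non-real points $z_n$ with ${\rm Im}\,z_n\to0$ are not treated.
\item Variance profiles of higher rank, such as block models, would require vector-valued characteristics.
\end{itemize}

\section{Resolvent flow}\label{sec:flow}

\subsection{Observables}
Let $M$ and $\D$ be $(n-k)\times n$ matrices, with $k\ge0$, and let $M(\zeta)=M+\zeta\D$. Fix $m\in[c,C]$ and parameters
\[
n^{-10}\le\eta'\le\eta\le C,\qquad \eta-\eta'=\frac{k}{nm}.
\]
Set $x=\eta\eta'$, $\vartheta=\eta'/\eta$ and $K=n\eta$. Define
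\begin{gather*}
L=\eta(x+MM^*)^{-1},\qquad R=\eta'(x+M^*M)^{-1},\qquad G=M^*(x+MM^*)^{-1},\\
B=L^{1/2}\D R^{1/2},\qquad
\G=\begin{pmatrix}L&-G^*\\G&R\end{pmatrix}=\begin{pmatrix}\eta'&M\\-M^*&\eta\end{pmatrix}^{-1}.
\end{gather*}
The singular value decomposition of $M$ gives
\begin{equation}\label{eq:ward}
\eta'L^2+\eta G^*G=L,\qquad \eta R^2+\eta'GG^*=R,\qquad R^{1/2}G=\vartheta^{1/2}GL^{1/2}.
\end{equation}
In particular $\|GL^{-1/2}\|^2\le1/\eta$, $\|R^{-1/2}G\|^2\le1/\eta'$ and $\|R\|\le1/\eta$. Let $\partial_{ij}$ be the holomorphic derivative in $M_{ij}$ and $E_{ij}$ the matrix unit. Then
\begin{equation}\label{eq:der}
\partial_{ij}L=-LE_{ij}G,\quad \partial_{ij}R=-GE_{ij}R,\quad \partial_{ij}G=-GE_{ij}G,\quad \partial_{ij}G^*=LE_{ij}R .
\end{equation}
Let $\Phi=\log\det(x+M(\zeta)M(\zeta)^*)$ and $h=\Phi_x/n$, where subscripts denote derivatives. We shall follow
\begin{align*}
e&=\eta h-m=\tfrac1n\Tr L-m, & a&=-\eta^2h_x=\tfrac1n\Tr L^2, & y&=\frac{2m}{\eta+\eta'}-2a,\\
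\psi&=\eta h_\zeta=-\tfrac1n\Tr L\D G, & \kappa&=\Phi_{\zeta\bar\zeta}=\|B\|_2^2, & Y&=\Tr(B^*B)^2 .
\end{align*}
We call $e$, $\eta a$, $\sqrt K\psi$, $\kappa$ and $Y$ the \emph{normalized observables}. The a priori bound in this section is
\begin{equation}\label{eq:apriori}
|e|+\eta a+\kappa\le C .
\end{equation}

In a \emph{flow}, $M$ evolves by $dM=-dW$ for a matrix martingale $W$, the parameters $\eta$ and $\eta'$ decrease at speed $m$, and $\D$ is fixed. We write $\A X$ for the drift of a process $X$. The function
\[
\omega=\frac{m(1-\vartheta)}{\eta+\eta'}\le\frac{k}{n\eta^2}
\]
vanishes if $k=0$, and $\int\omega\,dt\le1$ in general. Also $\int dt/\eta'\le C\ell$.

\subsection{Brownian noise}
We say that the noise is \emph{Brownian} if the entries of $W$ are independent real, or complex, Brownian motions with $\E|dW_{ij}|^2=dt/n$.

\begin{lemma}\label{lem:brown}
Suppose that the noise is Brownian and \eqref{eq:apriori} holds. With $\mathcal E=(K^{-1/4}+|e|)/\eta'$,
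\begin{align*}
\A e&=(\omega+\vartheta y+e/\eta)\,e+O(K^{-1/4}/\eta'), &
\A y&=(2\omega+\vartheta y)\,y+O(\mathcal E/\eta),\\
\A\psi&=(\omega+\vartheta y+2e/\eta)\,\psi+O(\mathcal E/\sqrt K), &
\A\kappa&=2n\vartheta|\psi|^2+O(\mathcal E),
\end{align*}
and $\A Y=O(\mathcal E)$. Each normalized observable has quadratic variation rate $O(K^{-1/2}/\eta')$. Moreover, for every fixed matrix $S\ge0$,
\begin{equation}\label{eq:SR}
|\A\Tr SR|\le C\,\mathcal E\,\Tr SR .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Complex noise.} The generator $n^{-1}\sum\partial_{ij}\bar\partial_{ij}$ commutes with derivatives in $x$ and $\zeta$. Since $\partial_{ij}\bar\partial_{ij}\Phi=L_{ii}R_{jj}$, it maps $\Phi$ to $nxh^2+kh$. We differentiate this identity and use $\dot x+2xh+k/n=2\eta'e$ to obtain
\begin{align*}
\A h&=h^2+2\eta'eh_x, & \A h_x&=(4h+2xh_x)h_x+2\eta'eh_{xx},\\
\A h_\zeta&=(2h+2xh_x)h_\zeta+2\eta'eh_{x\zeta}, & \A\kappa&=2nx|h_\zeta|^2+2\eta'e\kappa_x .
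\end{align*}
The spectral theorem gives $x|h_{xx}|\le2|h_x|$ and $x|\kappa_x|\le\kappa$. By \eqref{eq:ward}, $\|G\|_2^2\le Cn/\eta$ and
\[
x|h_{x\zeta}|\le 2(n\eta)^{-1}\vartheta^{-1/2}\|B\|_2\|G\|_2\le CK^{-1/2}/\eta'.
\]
Substituting $h=(m+e)/\eta$ and $xh_x=-\vartheta a$ yields the four equations.

Next, $n^{-1}\Tr R-m=\vartheta e$, so It\^o's formula gives
\begin{equation}\label{eq:AG}
\A\G=-e\,\G\diag(\vartheta,1)\G .
\end{equation}
By \eqref{eq:ward}, $\pm\A L\le|e|L/\eta$ and $\pm\A R\le|e|R/\eta$. This proves \eqref{eq:SR}. It also shows that the drifts of the four factors in $Y=\Tr(L\D R\D^*)^2$ contribute at most $4|e|Y/\eta$.

Put $Q=\D R\D^*$ and $Q'=\D^*L\D$. By \eqref{eq:der} and \eqref{eq:ward}, the covariations of two different factors of $Y$ are $n^{-1}$ times
\[
\Tr(GQG^*)\Tr(LQL),\qquad \Tr(RQ'R)\Tr(G^*Q'G),\qquad \Tr(GB)\Tr(G^*B^*BB^*),
\]
or their conjugates. We have
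\[
\|L\|\le(na)^{1/2}\le\Gamma/\eta,\qquad \Gamma:=C\sqrt K .
\]
So the three products are at most $C\Gamma/\eta^2$, $C/(\eta\eta')$ and $C\|G\|_2\|G\|\le C(n/\eta)^{1/2}/\eta'$. After division by $n$, each is $O(K^{-1/2}/\eta')$.

\emph{Quadratic variations.} The rate for $X$ is at most $Cn^{-1}\sum(|\partial_{ij}X|^2+|\bar\partial_{ij}X|^2)$. By \eqref{eq:der}, the gradients are, up to transposition and conjugation, bounded combinations of the following matrices.
\begin{itemize}
\item For $e$ and $\eta a$, they are $GL/n$ and $\eta GL^2/n$. Here $\|GL^r\|_2^2\le\eta^{-1}\Tr L^{2r+1}\le C\Gamma^{2r-1}n\eta^{-2r-1}$.
\item For $\kappa$ and $Y$, they are \emph{segments}: products $PB'P'$, where $B'$ is a nonempty word in $B$ and $B^*$, $P\in\{GL^{-1/2},R^{1/2}\}$ and $P'\in\{L^{1/2},R^{-1/2}G\}$. A segment has squared Hilbert--Schmidt norm at most $C\Gamma/(\eta\eta')$.
\item For $\sqrt K\psi$, they are $\sqrt K/n$ times $G\D GL$, $GL\D G$, $L^2\D R$ and $L\D GG^*$. Factoring out $B$ in the same way bounds the squared norms of these four matrices by $C\Gamma^3/(\eta^3\eta')$.
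\end{itemize}
The resulting rates are at most $C(\Gamma^3K^{-2}+\Gamma K^{-1})/\eta'\le CK^{-1/2}/\eta'$.

\emph{Real noise.} The generator has the additional part $(2n)^{-1}\sum(\partial_{ij}^2+\bar\partial_{ij}^2)$. For each of $L,R,G,G^*$, we have $\partial_{ij}^2=-2G_{ji}\partial_{ij}$. By Cauchy--Schwarz, terms in which both derivatives hit the same factor are at most $Cn^{-1}\|G\|_2$ times the gradient bounds above. This is $O(K^{-1/4}/\eta')$.

If the derivatives hit different factors, Cauchy--Schwarz gives $Cn^{-1}$ times one of the following: $\eta n^{-1}\|GL\|_2^2$ for $\eta a$; $\sqrt Kn^{-1}\|GL\|_2$ times the norm of a segment for $\sqrt K\psi$; the product of the norms of two segments for $\kappa$ and $Y$. All these terms are $O(K^{-1/2}/\eta')$.

Finally, the additional term for $\Tr SR$ is at most
\begin{equation}\label{eq:realSR}
Cn^{-1}\|G\|_2\|RSG\|_2\le CK^{-1/2}(\eta\eta')^{-1/2}\Tr SR . \qedhere
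\end{equation}
\end{proof}

\subsection{Sparse noise}
Let $t_{ij}$ be independent and uniform on $[0,1/p_{ij}]$, and realize the graph as $(A_n)_{ij}=\one\{t_{ij}\le1\}$. Let $\mathcal F_t$ be generated by the arrivals up to time $t$, and put
\[
W_{ij}(t)=\frac{\E[(A_n)_{ij}\mid\mathcal F_t]-p_{ij}}{\sqrt{np_{ij}}},\qquad 0\le t\le1 .
\]
This real martingale has one jump, of size at most $(np_{ij})^{-1/2}$. Its predictable quadratic variation has rate $\varrho_{ij}=n^{-1}\one\{t_{ij}\ge t\}(1+O(p_{ij}))$. Set $\sigma=C\ell^{-\xi/2}$. By Chernoff's bound, w.v.h.p.\ all degrees are at most $2n\max p_{ij}$. On this event, at all times,
\begin{equation}\label{eq:rates}
\text{jumps are at most }\sigma,\qquad \max_i\sum_j|\varrho_{ij}-\tfrac1n|\le\sigma,\qquad \max_j\sum_i|\varrho_{ij}-\tfrac1n|\le\sigma .
\end{equation}

A \emph{hybrid flow} has $k=0$ and $\|\D\|\le C$, and starts at time $0$ with $\eta\ge c$. Its noise is the above martingale up to a time $u\in[0,1]$, and is Brownian afterwards. In particular $\eta'=\eta$ and $\|\G\|\le1/\eta$.

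Let $F=\left(\begin{smallmatrix}0&\D\\0&0\end{smallmatrix}\right)$. For a word $\pi=\pi_1\cdots\pi_r$ that alternates between $F$ and $F^*$, write $|\pi|=r$ and $\G_\pi=\G\pi_1\G\cdots\pi_r\G$. The empty word gives $\G$. For hybrid flows we use a further a priori bound:
\begin{equation}\label{eq:entries}
|(\G_\pi)_{\mu\nu}|\le C\qquad\text{for all }\mu,\nu\text{ and all }|\pi|\le2 .
\end{equation}

\begin{lemma}\label{lem:jump}
Consider a hybrid flow for which \eqref{eq:apriori}, \eqref{eq:rates} and \eqref{eq:entries} hold.
\begin{enumerate}[label=(\roman*)]
\item For a normalized observable, the drift differs from the one in Lemma~\ref{lem:brown} by $O((\sigma+K^{-1})/\eta)$. The quadratic variation rate is $O((K^{-1/2}+\sigma)/\eta)$ and the jumps are $O(\sigma)$.
\item An entry $(\G_\pi)_{\mu\nu}$ with $|\pi|\le2$ has drift $O((|e|+K^{-1/2}+\sigma)/\eta)$, quadratic variation rate $O((K^{-1}+\sigma)/\eta)$ and jumps $O(\sigma)$.
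\end{enumerate}
\end{lemma}

\begin{proof}
Put $v_\mu=\sum_{|\pi|=2}|(\G_\pi)_{\mu\mu}|$. The matrix $\G^*$ agrees with $\G$ up to the signs of the off-diagonal blocks. Hence
\[
v_\mu=\Big|e_\mu^{t}\tbinom{L}{G}\D R^{1/2}\Big|^2+\Big|e_\mu^{t}\tbinom{-G^*}{R}\D^*L^{1/2}\Big|^2 ,
\]
where $e_\mu$ is a basis vector. With \eqref{eq:ward} and $\|B\|\le C$, this gives the following facts for words of length at most $4$.
\begin{enumerate}[label=(\alph*)]
\item $\sum_\mu v_\mu=2\kappa/\eta$ and $\|\G_\pi\|\le C/\eta$.
\item The rows and columns of $\G$ have squared norm at most $C/\eta$. If $|\pi|\ge1$, the $\mu$-th row and column of $\G_\pi$ have squared norm at most $Cv_\mu/\eta$. In particular $\|\G_\pi\|_2\le C/\eta$.
\item If $|\pi|\ge2$ then $|(\G_\pi)_{\mu\nu}|\le C(v_\mu+v_\nu)$. If $|\pi|=1$ then $|(\G_\pi)_{\mu\mu}|^2\le Cv_\mu$.
\end{enumerate}

\emph{Effect of a jump.} Below, $i$ is an index in the first block of $\G$ and $j$ an index in the second. For small real $b$, expand $X(M+bE_{ij})=\sum_rX_rb^r$. We claim that $|X_r|\le C^rq_{ij}$ for $r\ge1$, where
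\begin{equation}\label{eq:tame}
q_{ij}=q_i+q_j+q'_{ij}\le C,\qquad \sum_\mu q_\mu\le\frac C\eta,\qquad \sum_{i,j}q'_{ij}\le\frac C{\eta^2}.
\end{equation}
The coefficient $X_r$ is a sum of at most $C^r$ terms. Each is obtained by cutting the product that defines $X$ at $r$ places and inserting the indices $i,j$ there.

If $X=(\G_\pi)_{\mu\nu}$, the first and last factors of each term are entries in row $\mu$ and column $\nu$. We take $q_\lambda=\sum_{|\pi'|\le2}(|(\G_{\pi'})_{\mu\lambda}|^2+|(\G_{\pi'})_{\lambda\nu}|^2)$ and $q'=0$, and use (b).

For the normalized observables we take
\[
q_\mu=v_\mu+K^{-1},\qquad q'_{ij}=\sum_{|\pi|=1}\big(|(\G_\pi)_{ij}|^2+|(\G_\pi)_{ji}|^2\big).
\]
For $\kappa=\Tr F\G F^*\G$ and $Y=\Tr(F\G F^*\G)^2$, each term contains an entry with $|\pi|\ge2$, or two entries with $|\pi|=1$. So (c) applies. For the other three observables, some factors are entries of products of several $\G_\pi$ separated by block projections. By (a) and (b), each such projection costs a factor $C/\eta$. This gives $C^r/K$ for $e$ and $\eta a$, and $C^r(q_{ij}/K)^{1/2}\le C^rq_{ij}$ for $\sqrt K\psi$. The claim follows.

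Since $W$ is a martingale, the noise contributes $\sum\varrho_{ij}(X_2+O(\sigma q_{ij}))$ to the drift. For real Brownian noise it contributes $n^{-1}\sum X_2$. By \eqref{eq:rates} and \eqref{eq:tame}, the difference is
\begin{equation}\label{eq:jumperr}
O\Big(\frac\sigma\eta+\frac1n\sum q'_{ij}\Big).
\end{equation}
The quadratic variation rate is at most $Cn^{-1}\sum(|X_1|^2+\sigma^2q_{ij}^2)$, and the jumps are at most $C\sigma$. This proves (i).

\emph{Entries under Brownian noise.} The gradient of $(\G_\pi)_{\mu\nu}$ is a sum of products of a row and a column. By (b), the quadratic variation rate is $O(1/(K\eta))$. The drifts \eqref{eq:AG} of the individual factors contribute $O(|e|/\eta)$. The covariation of two factors is the product of a row and a column, times the normalized trace of a diagonal block of some $\G_{\pi'}$ with $|\pi'|\ge1$. By (a) and (c), that trace is $O(K^{-1/2})$. The additional terms for real noise have the form
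\[
\frac1n\sum_{i,j}(\G_{\pi'})_{\mu i}(\G_{\pi''})_{ji}(\G_{\pi'''})_{j\nu},
\]
possibly with $i$ and $j$ exchanged. They are $O(1/(K\eta))$ by (a) and (b). This proves (ii).
\end{proof}

\subsection{The main estimate}
A \emph{reference solution} is a deterministic solution of
\[
\dot y_*=y_*^2,\qquad \dot\psi_*=y_*\psi_*,\qquad \dot\kappa_*=2n|\psi_*|^2
\]
with $|y_*|+\sqrt n|\psi_*|+|\kappa_*|\le C$. If $k>0$, we also require $y_*=\psi_*=0$.

\begin{proposition}\label{prop:flow}
Consider a flow with Brownian noise, or a hybrid flow, and let $N$ be the final value of $K$. Assume $N\ge\ell^{300}$, and $\sigma\le1/N$ in the hybrid case. Suppose that the five quantities
\begin{equation}\label{eq:five}
|e|,\qquad \eta|y-y_*|,\qquad \sqrt K|\psi-\psi_*|,\qquad |\kappa-\kappa_*|,\qquad Y
\end{equation}
are initially at most $N^{-1/4}$. Then w.v.h.p.\ they remain bounded by $N^{-1/5}$, $N^{-1/6}$, $N^{-1/7}$, $N^{-1/8}$ and $N^{-1/8}$, respectively. For a hybrid flow, \eqref{eq:entries} also holds w.v.h.p.\ at all times.
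\end{proposition}

\begin{proof}
Stop the flow when one of the five bounds fails. In the hybrid case, stop also when \eqref{eq:rates} fails, or when an entry in \eqref{eq:entries} has moved by $1$ from its initial value, which is $O(1)$. Up to this time \eqref{eq:apriori} holds, and $\int(\omega+|y|+|e|/\eta)\,dt\le C$.

We use Freedman's inequality \cite[Lemma 2.1]{vdG}: a real martingale started at $0$, with jumps at most $J$ and predictable quadratic variation at most $V$, exceeds $r$ with probability at most $\exp(-r^2/(2V+2Jr))$. We apply it at the $O(\ell)$ times at which $\eta$ has halved. By Lemmas~\ref{lem:brown} and~\ref{lem:jump}, w.v.h.p.\ the martingale parts of $e,y,\psi,\kappa,Y$ up to time $t$ are at most $\ell^3N^{-1/4}$ times $1,\eta_t^{-1},K_t^{-1/2},1,1$, respectively.

Now subtract the reference equations and apply Gr\"onwall's lemma to each equation in turn. We obtain
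\[
|e|\le C\ell^3N^{-1/4},\qquad \eta|y-y_*|\le C\ell N^{-1/5},\qquad \sqrt K|\psi-\psi_*|\le C\ell N^{-1/6}.
\]
In the last bound, the source $(y-y_*+2e/\eta)\psi_*$ was controlled by $|\psi_*|\le CK^{-1/2}$. Before the stopping time, $n\big||\psi|^2-|\psi_*|^2\big|\le CN^{-1/7}/\eta$. Therefore
\[
|\kappa-\kappa_*|\le C\ell N^{-1/7},\qquad Y\le C\ell N^{-1/5}.
\]
By Lemma~\ref{lem:jump}(ii) and a union bound, the entries in \eqref{eq:entries} move by $o(1)$. Since $N\ge\ell^{300}$, all these bounds improve on the stopping thresholds. So w.v.h.p.\ the flow is not stopped.
\end{proof}

We now specialize to the graph. From here on $m_*,\alpha,\beta,\gamma_n$ are evaluated at $z_n$, and we fix a radius $\rho$. Put
\begin{equation}\label{eq:M}
\D=\frac{\diag(d_i)}{\sqrt{n\gamma_n}},\qquad
M^u_t(\zeta)=z_n\diag(d_i)+\zeta\D-\Big(\sqrt{p_{ij}/n}\Big)_{ij}-W_t ,
\end{equation}
where $W$ is the hybrid noise with switching time $u$. Multiplying $M^1_1(\zeta)$ on the left by $\sqrt{n/\w}\,\diag(w_i^+)^{1/2}$ and on the right by $\diag(w_j^-)^{1/2}$ gives $z_n+\zeta/\sqrt{n\gamma_n}-A_n/\sqrt{s_n}$. Thus $\Theta_n$ is the zero set of $\det M^1_1(\zeta)$.

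\begin{corollary}\label{cor:square}
Let $A$ be a constant and let $\xi$ be large in terms of $A$. Let $1-\ell^A/n\le t\le1$, $\ell^{300}\le N\le\ell^A$ and $u\in[0,1]$. Evaluate the observables of $M^u_t(\zeta)$ at $\eta=\eta'=N/n$ and $m=m_*$. Then w.v.h.p., for all $|\zeta|\le\rho$,
\[
\max\{|e|,\ \eta|y|,\ \sqrt N|\psi|,\ |\kappa-1|,\ Y\}\le2N^{-1/8},\qquad \max_{\mu,\nu}|\G_{\mu\nu}|\le C .
\]
\end{corollary}

\begin{proof}
Let $m_0(\eta)=\langle\eta/(\eta^2+|z_n|^2d^2)\rangle$. We have $m_0(m_*)=m_*$ and $1-m_0'(m_*)=2m_*^2\alpha\ge c$. So there is $\eta(0)=m_*+O(\ell^A/n)$ with $\eta(0)-t\,m_0(\eta(0))=N/n$. Run the flow from $\eta(0)$ with speed $m=m_0(\eta(0))$.

At time $0$, the matrix \eqref{eq:M} differs from $z_n\diag(d_i)$ by a matrix of rank one and a matrix of norm $O(n^{-1/2})$. Since $\eta(0)\ge c$, the quantities \eqref{eq:five} are initially $O(n^{-1/2})$ if we take
\[
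y_*(0)=1-2m_*^2\alpha,\qquad \psi_*(0)=-\frac{m_*\bar z_n\beta}{\sqrt{n\gamma_n}},\qquad \kappa_*(0)=\frac{m_*^2\beta}{\gamma_n}.
\]
The reference solution is obtained by dividing $y_*(0)$ and $\psi_*(0)$ by $1-ty_*(0)\ge c$. Hence
\[
\kappa_*(1)=\kappa_*(0)+\frac{2n|\psi_*(0)|^2}{2m_*^2\alpha}=\frac{\beta(m_*^2\alpha+|z_n|^2\beta)}{\gamma_n\alpha}=1 .
\]
Proposition~\ref{prop:flow} gives the claim for each $\zeta$. All quantities are $n^C$-Lipschitz in $\zeta$, so a union bound over a net concludes the proof.
\end{proof}

\section{Kernel curves and Gaussian determinants}\label{sec:det}

Let $M(\zeta)=M+\zeta\D$ be an $(n-k)\times n$ matrix of full rank, and let $V=\ker M$. With respect to $\C^n=V^\perp\oplus V$, write $M(\zeta)=(M_\perp(\zeta),\ \zeta\D|_V)$. Wherever $M_\perp(\zeta)$ is invertible, $\ker M(\zeta)$ is the range of
\[
X(\zeta)=\binom{Z(\zeta)}{I_k},\qquad Z(\zeta)=-\zeta M_\perp(\zeta)^{-1}\D|_V .
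\]
Put $Z_1=Z'(0)$. At $x=0$, the observables of Section~\ref{sec:flow} become
\[
\kappa(\zeta)=\partial_\zeta\partial_{\bar\zeta}\log\det M(\zeta)M(\zeta)^*,\qquad \kappa(0)=\|Z_1\|_2^2,\qquad Y(0)=\Tr(Z_1^*Z_1)^2 .
\]

\begin{lemma}[Rigidity]\label{lem:rigid}
Consider a sequence of such pencils, of full rank for $|\zeta|\le3\rho$. Suppose that $\kappa(\zeta)\to1$ uniformly on this disk, and that $\|Z_1\|\to0$. Then eventually $M_\perp(\zeta)$ is invertible for $|\zeta|\le\rho$, and
\[
\sup_{|\zeta|\le\rho}\|Z(\zeta)-\zeta Z_1\|_2\to0 .
\]
\end{lemma}

\begin{proof}
Let $\varpi(\zeta)$ be the vector of maximal minors of $M(\zeta)$, in an orthonormal basis adapted to $V^\perp\oplus V$. It is holomorphic, and $|\varpi|^2=\det MM^*$. The Laplacian of $\log|\varpi|^2-|\zeta|^2$ tends to zero uniformly. So there are holomorphic functions $g$ on $|\zeta|<3\rho$ such that $\tilde\varpi=e^{-g}\varpi$ satisfies $\log|\tilde\varpi|^2-|\zeta|^2\to0$ uniformly.

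The inner products $\tilde\varpi(\zeta')^*\tilde\varpi(\zeta)$ are bounded and holomorphic in $(\zeta,\bar\zeta')$. Such a function is determined by its values on the diagonal $\zeta'=\zeta$. By Montel's theorem, they converge locally uniformly to $e^{\zeta\bar\zeta'}$.

The only nonzero coordinate of $\varpi(0)$ is $\det M_\perp(0)$. Taking $\zeta'=0$ shows that $e^{-g}\det M_\perp$ is uniformly close to a constant of modulus one on $|\zeta|\le2\rho$. Hence $M_\perp$ is invertible there, and
\[
\sum_{r\ge0}\Tr\Lambda^r\big(Z(\zeta')^*Z(\zeta)\big)=\det\big(I+Z(\zeta')^*Z(\zeta)\big)\longrightarrow e^{\zeta\bar\zeta'},
\]
where $\Lambda^r$ is the $r$-th exterior power.

Write $Z=\sum_{r\ge1}Z_r\zeta^r$ and fix $r\ge2$. The coefficient of $(\zeta\bar\zeta')^r$ on the left is a sum of squared norms, and is at least $\|Z_r\|_2^2+\|\Lambda^rZ_1\|_2^2$. It tends to $1/r!$. Now $\|\Lambda^rZ_1\|_2^2$ is the $r$-th elementary symmetric function of the eigenvalues of $Z_1^*Z_1$. These eigenvalues have sum tending to $1$ and maximum tending to $0$, so this function also tends to $1/r!$. Therefore $\|Z_r\|_2\to0$. Since $\|Z\|_2$ is bounded on $|\zeta|\le2\rho$, Cauchy's estimates control the tail of the series.
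\end{proof}

\begin{lemma}[Gaussian determinants]\label{lem:gdet}
Let $\Xi=(\Xi_1,\Xi_0)$ be a standard Gaussian $k\times n$ matrix over $\mathbb F$, where $\Xi_0$ is $k\times k$ and $k=k(n)\to\infty$. Let $Z(\zeta)$ be deterministic and holomorphic on $|\zeta|\le2\rho$. Assume that $Z_1=Z'(0)$ has entries in $\mathbb F$, and that
\[
\sup_{|\zeta|\le2\rho}\|Z(\zeta)-\zeta Z_1\|_2\to0,\qquad \|Z_1\|_2\to1,\qquad \|Z_1\|\to0 .
\]
Then the functions $f_Z(\zeta)=\det(\Xi_0+\Xi_1Z(\zeta))/\det\Xi_0$ are tight in the space of holomorphic functions on $|\zeta|<\rho$. For two such sequences $Z$ and $\tilde Z$, the L\'evy--Prokhorov distance between the laws of $f_Z$ and $f_{\tilde Z}$ tends to zero.
\end{lemma}

\begin{proof}
The minors of a standard Gaussian matrix are orthogonal in $L^2$, a fact also used in \cite{BCG}. So for every deterministic $T$,
\[
\E|\det(I+\Xi_1T)|^2=\sum_rr!\,\|\Lambda^rT\|_2^2=\int_0^\infty e^{-s}\det(I+sT^*T)\,ds .
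\]
Suppose that $T$ is within Hilbert--Schmidt distance $1/2$ of a matrix of rank at most $J_0$ and norm at most $b$. Then the integrand is at most $e^{-3s/4}(1+s(b+1)^2)^{J_0}$. By Cauchy's estimates, the map $T\mapsto\det(I+\Xi_1T)\in L^2$ is therefore Lipschitz on the $1/4$-neighbourhood of these matrices. The Lipschitz constant depends only on $J_0$ and $b$.

Write $\Xi_0^{-1}=\sqrt k\,O\diag(\theta_j)O'$ with $\theta_1\ge\theta_2\ge\cdots$, where $O,O'$ are Haar distributed over $\mathbb F$ and independent of $\theta$. The variable $\theta_1$ is tight \cite{Ed}. Let $\Xi_*$ be $\Xi_0$ with $J\ge2$ rows deleted. Interlacing and the mean of the inverse Wishart law give
\[
\E\sum_{j>J}\theta_j^2\le\frac1k\,\E\Tr(\Xi_*\Xi_*^*)^{-1}\le\frac1{J-1}.
\]

Absorbing $O'$ into $\Xi_1$, we have $f_Z=\det(I+\Xi_1T(\zeta))$ with $T(\zeta)=\sqrt k\,Z(\zeta)O\diag(\theta_j)$. Averaging over $O$ shows two things. First, replacing $Z(\zeta)$ by $\zeta Z_1$ changes $T$ by $o(1)$ in Hilbert--Schmidt norm, in probability. Second, setting $\theta_j=0$ for $j>J$ changes $T$ by $O(J^{-1/2})$ in the same sense. By holomorphy, both statements are uniform on $|\zeta|\le3\rho/2$.

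The Gram matrix of the first $J$ columns of $\sqrt kZ_1O$ has mean $\|Z_1\|_2^2I_J$, and its entries have variance $O(\Tr(Z_1^*Z_1)^2)\to0$. So these columns are asymptotically orthonormal. Thus, when $J$ and $n$ are large, $T(\zeta)$ is with high probability uniformly close to $\zeta P\diag(\theta_1,\dots,\theta_J,0,\dots,0)$, where the first $J$ columns of $P$ are orthonormal over $\mathbb F$.

Choose $J_0$ and $b$ first, so that with high probability these matrices lie in the $1/8$-neighbourhood considered above for all $J$. Then let $J$ be large. The Lipschitz bound and holomorphy show that $f_Z$ is uniformly close, in probability, to
\[
\det\big(I_J+\zeta\,\Xi^{(J)}\diag(\theta_1,\dots,\theta_J)\big),
\]
where $\Xi^{(J)}$ is a standard Gaussian $J\times J$ matrix independent of $\theta$. For fixed $J$ this sequence is tight, and its law does not depend on $Z$.
\end{proof}

\begin{lemma}\label{lem:small}
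Let $\Xi$ be a real or complex standard Gaussian $k\times n$ matrix. Let $X$ and $E$ be deterministic complex matrices of sizes $n\times k$ and $k\times k$, with $X^*X\ge I$. Then
\[
\E\|(\Xi X+E)^{-1}\|^{1/2}\le Ck,\qquad 
\E\bigg|\log\Big|\frac{\det(\Xi X+E)}{\det\Xi X}\Big|\bigg|\le Ck^2\|E\|^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\delta_i$ be the distance from the $i$-th row of $\Xi X+E$ to the span of the other rows. Given those rows, $\delta_i=|\Xi_{i\cdot}Xv+b|$ for a unit vector $v$ and a constant $b$. Since $|Xv|\ge1$, we have $\p(\delta_i\le s)\le Cs$. The first bound follows from $\|(\Xi X+E)^{-1}\|_2^2=\sum_i\delta_i^{-2}$. For the second, the ratio of determinants is at most $(1+\|E\|\|(\Xi X)^{-1}\|)^k$, and its inverse is at most $(1+\|E\|\|(\Xi X+E)^{-1}\|)^k$. Now use $\log(1+s)\le\sqrt s$.
\end{proof}

\section{Bulk analysis: Gaussian-divisible case}\label{sec:gauss}

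Let $\mathbb F=\C$ in case (i) of Theorem~\ref{thm:main} and $\mathbb F=\R$ in case (ii). From now on, Brownian noise is taken over $\mathbb F$. Set
\[
k=\lceil\ell^{300}\rceil,\qquad K_0=k^{400},\qquad t_1=1-\frac{K_0}n,\qquad \tau=\frac{K_0}{n^2}.
\]
In this section we study $M(\zeta)=M_1^{t_1}(\zeta)$. It equals $\hat M(\zeta)=M_{t_1}^{t_1}(\zeta)$ minus $\sqrt\tau$ times an independent standard Gaussian matrix.

\subsection{Removing rows}
Let the columns of $U$ be the left singular vectors of $\hat M(0)$ for its $k$ smallest singular values. Complete $U$ to a unitary matrix $(U_\perp,U)$, which we choose real if $\mathbb F=\R$. After this rotation, $M(\zeta)$ consists of two blocks of rows,
\[
M^-(\zeta)=U_\perp^*M(\zeta),\qquad H(\zeta)=\Delta(\zeta)-\sqrt\tau\,\Xi,\qquad \Delta(\zeta):=U^*\hat M(\zeta).
\]
Here $\Xi$ is a standard Gaussian $k\times n$ matrix, independent of $(\hat M,M^-)$. Let $P(\zeta)$ be the orthogonal projection onto $\ker M^-(\zeta)$.

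\begin{lemma}\label{lem:rows}
There is an event $\Omega$, determined by $(\hat M,M^-)$ and holding w.v.h.p., with the following properties.
\begin{enumerate}[label=(\roman*)]
\item On $\Omega$, for all $|\zeta|\le\rho$, the matrix $M^-(\zeta)$ has full rank and $\|M^-(\zeta)^\dagger\|_2\le Cn$. Its observables at $x=0$ satisfy $|\kappa-1|+Y\le Ck^{-1/8}$.
\item For each $|\zeta|\le\rho$,
\[
\E\big[\one_\Omega\|\Delta(\zeta)P(\zeta)\|_2^2\big]\le\tau k^{-20},\qquad 
\E\big[\one_\Omega\|\Delta(\zeta)M^-(\zeta)^\dagger\|_2^2\big]\le\ell^{C}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the removed singular values.} Apply Corollary~\ref{cor:square} to $\hat M(0)$ at $\eta=5k/(m_*n)$. Let $s_j$ be its singular values and $\theta_j=\eta^2/(\eta^2+s_j^2)$. Then $\sum\theta_j=(5+o(1))k$ and $\sum\theta_j^2=(5/2+o(1))k$. The indices with $\theta_j<1/4$ contribute at most $(5/4+o(1))k$ to the second sum. So at least $k$ indices have $\theta_j\ge1/4$, and w.v.h.p.
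\begin{equation}\label{eq:Delta0}
\|\Delta(0)\|\le Ck/n .
\end{equation}

\emph{Step 2: initial data.} The matrix $M^-$ is the endpoint of a Brownian flow on $[t_1,1]$, started from $U_\perp^*\hat M$, with $U_\perp^*\D$ in place of $\D$. We take $m=m_*$, and we run the flow twice, with final values $\eta'=n^{-10}$ and $\eta'=1/n$. In either case, let $\hat\eta=\sqrt{\eta\eta'}$ at time $t_1$, so that $\hat\eta\sim m_*K_0/n$.

Let $\hat L(\zeta),\hat R(\zeta),\hat G(\zeta),\hat B(\zeta)$ be the matrices of Section~\ref{sec:flow} for the square matrix $\hat M(\zeta)$ at $\eta=\eta'=\hat\eta$. By Corollary~\ref{cor:square}, w.v.h.p.\ $\|\hat B(\zeta)\|\le Y^{1/4}\le k^{-12}$ for all $|\zeta|\le\rho$.

Let $\Pi(\zeta)$ be the orthogonal projection onto $\{(\hat\eta v,\hat M(\zeta)v):v\in\C^n\}$. This subspace and its complement have the orthonormal frames
\[
\binom{\hat\eta}{\hat M}(\hat\eta^2+\hat M^*\hat M)^{-1/2},\qquad \binom{-\hat M^*}{\hat\eta}(\hat\eta^2+\hat M\hat M^*)^{-1/2}.
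\]
They show that $\|(I-\Pi(\zeta'))\Pi(\zeta)\|=|\zeta-\zeta'|\,\|\hat L(\zeta')^{1/2}\D\hat R(\zeta)^{1/2}\|$. In particular $\Pi$ moves at speed $\|\hat B\|$ in operator norm. Integrating along $[0,\zeta]$ gives $\|\hat L(0)^{1/2}\D\hat R(\zeta)^{1/2}\|\le k^{-12}$. By \eqref{eq:Delta0}, $UU^*\le2\hat\eta\hat L(0)$. Hence
\begin{equation}\label{eq:UDR}
\|U^*\D\hat R(\zeta)^{1/2}\|^2+\|\Delta(\zeta)\hat R(\zeta)^{1/2}\|^2\le C\hat\eta k^{-24}.
\end{equation}

Let $L^-,R^-,G^-$ be the corresponding matrices for $U_\perp^*\hat M(\zeta)$, still at $\eta=\eta'=\hat\eta$, extended by zero on the range of $U$. Then
\[
(R^-)^{-1}=\hat R^{-1}-\Delta^*\Delta/\hat\eta,\qquad L^-=\hat L-\hat LU(U^*\hat LU)^{-1}U^*\hat L,\qquad G^-=\hat M^*L^-/\hat\eta .
\]
By \eqref{eq:UDR}, $\hat R\le R^-\le(1+Ck^{-24})\hat R$. Also $L^-\le\hat L$, and both $\hat L-L^-$ and $\hat G-G^-$ have rank at most $k$. This has the following consequences.
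\begin{itemize}
\item The observables $e$ and $\hat\eta a$ change by $O(k/K_0)$.
\item The observable $\kappa$ changes by $O(k^{-24}+k\|\hat B\|^2)$, and $Y$ at most doubles.
\item The matrix $L\D G$ has norm $O(1/\hat\eta)$ in both cases, and it changes by a matrix of rank at most $2k$. So $\sqrt{K_0}\,\psi$ changes by $O(k/\sqrt{K_0})$.
\end{itemize}
Passing from $(\hat\eta,\hat\eta)$ to $(\eta,\eta')$ multiplies $L$ and $R$ by $1+O(k/K_0)$. Thus, with $y_*=\psi_*=0$ and $\kappa_*=1$, the quantities \eqref{eq:five} are at most $1/k$ at time $t_1$.

\emph{Step 3: the flow.} The final value of $K$ is of order $k$ and at least $k$. We apply Proposition~\ref{prop:flow} conditionally on $\hat M$, together with a net in $\zeta$. Let $\Omega$ be the event that Steps 1 and 2 and the conclusions of the proposition hold.

Consider the flow ending at $\eta'=n^{-10}$. At time $1$ we have $\eta\asymp k/n$ and $\|L\|\le C\sqrt k/\eta$. Hence the least singular value $s_{\min}$ of $M^-(\zeta)$ satisfies $s_{\min}^2\ge ck^{3/2}/n^2$, and $x/s_{\min}^2\le n^{-8}$. So setting $x=0$ changes $\kappa$ and $Y$ by $O(1/n)$. Moreover $\|(M^-)^\dagger\|_2^2\le2\Tr L/\eta\le Cn^2$. This proves (i).

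For (ii), let $S=\D^*UU^*\D$. By \eqref{eq:UDR}, $\Tr SR\le C\hat\eta k^{-23}$ at time $t_1$. Up to the stopping time of Proposition~\ref{prop:flow}, we have $\int\mathcal E\,dt\le1$. By \eqref{eq:SR}, the same bound therefore holds for $\E[\one_\Omega\Tr SR]$ at time $1$, for both flows.

For the first flow, $P\le\eta R\le CkR/n$. For the second, $x\le s_{\min}^2$, so $(M^-)^\dagger(M^-)^{\dagger*}\le2nR$. Since $\Delta(\zeta)=\Delta(0)+\zeta U^*\D$, these inequalities and \eqref{eq:Delta0} give (ii).
\end{proof}

\subsection{Local statistics}
For a square pencil $M(\zeta)$ and $f\in C_c^\infty(\C)$, write
\[
\Phi_\eta(\zeta)=\log\det\big(\eta^2+M(\zeta)M(\zeta)^*\big),\qquad 
S_\eta(f)=\frac1{4\pi}\int\nabla^2f\;\Phi_\eta\,d^2\zeta .
\]
Thus $S_0(f)$ is the sum of $f$ over the zeros of $\det M(\zeta)$.

\begin{proposition}\label{prop:gauss}
There is an absolute constant $A_0$ such that, with $\eta_\circ=\ell^{-A_0}/n$, the pencil $M_1^{t_1}$ has the following properties.
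\begin{enumerate}[label=(\roman*)]
\item $\sup_{|\zeta|\le\rho}\E[\Phi_{2\eta_\circ}(\zeta)-\Phi_0(\zeta)]\to0$.
\item For every real $f\in C_c^\infty(\C)$, $S_{\eta_\circ}(f)$ converges in distribution to $\Gin_{\mathbb F}(f)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Fix $\zeta$ and work on $\Omega$. Let $H_0$ be the restriction of $H(\zeta)$ to $\ker M^-(\zeta)$. With respect to this kernel and its complement, $M(\zeta)$ is block triangular. Its inverse has $n-k$ rows given by $(M^-)^\dagger$, and $k$ further rows of norm at most $\|H_0^{-1}\|(1+\|H(M^-)^\dagger\|)$. Therefore
\[
\Phi_\eta-\Phi_0\le\eta^2\|(M^-)^\dagger\|_2^2+k\log\Big(1+\eta^2\|H_0^{-1}\|^2\big(1+\|H(M^-)^\dagger\|\big)^2\Big).
\]
Lemma~\ref{lem:small} gives $\E[\one_\Omega\|H_0^{-1}\|^{1/2}]\le Ck\tau^{-1/4}\le Ck\sqrt n$. Lemma~\ref{lem:rows} gives $\E[\one_\Omega\|H(M^-)^\dagger\|]\le\ell^C$. Using $\log(1+s^2)\le Cs^{1/4}$ and Cauchy--Schwarz, we get
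\[
\E[\one_\Omega(\Phi_\eta-\Phi_0)]\le(n\eta)^{1/4}\ell^C\qquad\text{for }\eta\le1/n .
\]
Lemma~\ref{lem:small}, applied to the whole matrix, bounds the second moment of $\Phi_\eta-\Phi_0$ by $n^C$. So the complement of $\Omega$ is negligible, and (i) holds for large $A_0$.

(ii) By (i), it suffices to consider $S_0(f)$. Take $\rho$ so large that $f$ is supported in $|\zeta|<\rho/6$. On $\Omega$, Lemma~\ref{lem:rigid} applies to $M^-$. For $|\zeta|\le\rho/3$, the Schur complement formula gives
\[
|\det M(\zeta)|=\tau^{k/2}\,|\det M^-_\perp(\zeta)|\;\big|\det\big(\Xi X(\zeta)-\tau^{-1/2}\Delta(\zeta)X(\zeta)\big)\big| .
\]
The factor $\det M_\perp^-$ has no zeros in this disk. The matrix $X(\zeta)$ has bounded norm, and its range is $\ker M^-(\zeta)$. By Lemmas~\ref{lem:rows}(ii) and~\ref{lem:small}, dropping the term $\tau^{-1/2}\Delta X$ changes the logarithm of the last factor by $O(k^{-3})$ in $L^1(\Omega)$.

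Hence $S_0(f)$ differs by $o(1)$, in probability, from the sum of $f$ over the zeros of $f_Z$. Since $f_Z(0)=1$, no limit point of $f_Z$ vanishes identically. By Lemma~\ref{lem:gdet} and Hurwitz's theorem, the law of $S_0(f)$ is asymptotically independent of the model.

To identify this law, apply the same argument to the pencil $\zeta/\sqrt n-W_1$, where $W$ is Brownian over $\mathbb F$ on all of $[0,1]$. This is \eqref{eq:M} with $d_i=1$, $z_n=0$, $u=0$ and no mean term, so the proofs of Corollary~\ref{cor:square} and Lemma~\ref{lem:rows} apply unchanged. Its zeros are the eigenvalues of a standard Gaussian matrix over $\mathbb F$, which converge to $\Gin_{\mathbb F}$.
\end{proof}

\section{Bulk analysis: sparse case}\label{sec:sparse}

It remains to move the switching time $u$ from $t_1$ to $1$. In case (i) of Theorem~\ref{thm:main}, this replaces complex noise by real noise. We first show that the matrix is nearly orthogonal to its complex conjugate, in the relevant sense.

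\subsection{Decorrelation of conjugate points}

\begin{lemma}\label{lem:conj}
Suppose that $|{\rm Im}\,z_n|\ge c_0$. Let $A_1\ge300$ be a constant, let $\eta_1=\ell^{A_1}/n$, and let $\xi$ be large in terms of $A_1$. For $u\in[0,1]$ and $|\zeta|,|\zeta'|\le\rho$, let $R$ and $\tilde R$ be the matrices of Section~\ref{sec:flow} for $M_1^u(\zeta)$ and $\overline{M_1^u(\zeta')}$, at $\eta=\eta'=\eta_1$. Then
\[
\frac{\eta_1}n\,\E\Tr R\tilde R\le C(\eta_1+\sigma).
\]
\end{lemma}

\begin{proof}
Run the flow of Corollary~\ref{cor:square} for both matrices, with $N=n\eta_1$, and stop it as in Proposition~\ref{prop:flow}. Tildes refer to the second matrix. Set
\[
T=\tfrac1n\Tr G\tilde G^*,\qquad r=\tfrac1n\Tr R\tilde R,\qquad l=\tfrac1n\Tr L\tilde L,\qquad 
\mathcal T=\begin{pmatrix}T&r\\l&\bar T\end{pmatrix}.
\]
Up to time $u$ the two matrices have the same real noise. By \eqref{eq:der}, the second-order terms that pair $\partial_{ij}$ on one matrix with $\bar\partial_{ij}$ on the other contribute $T^2+rl$, $2r\,{\rm Re}\,T$ and $2l\,{\rm Re}\,T$ to the drifts of $T$, $r$ and $l$. These are the entries of $\mathcal T^2$. After time $u$ the two noises are complex conjugate, and these terms are absent.

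The drifts \eqref{eq:AG} contribute $O((|e|+|\tilde e|)/\eta^2)$. The remaining second-order terms contain two holomorphic or two antiholomorphic derivatives. By Cauchy--Schwarz, $\|\G\|\le1/\eta$ and $\|\G\|_2^2\le Cn/\eta$, they are $O(1/(K\eta^2))$. The entries of $\eta\mathcal T$ satisfy \eqref{eq:tame} with $q_\mu=1/K$ and $q'=0$, for the same reason as $\eta a$. By \eqref{eq:jumperr}, the jumps add an error $O(\sigma/\eta^2)$. Thus
\[
\A\mathcal T=\one_{\{t\le u\}}\mathcal T^2+O(N^{-1/5}/\eta^2),
\]
and $\eta\mathcal T$ has quadratic variation rate $O((K^{-1}+\sigma)/\eta)$ and jumps $O(\sigma)$.

Up to an error $O(n^{-1/2})$, the initial value $\mathcal T_0$ has $T=\bar z_n^2\beta$ and $r=l=m_*^2\alpha$. For these values and $0\le t\le1$, the identity $m_*^2\alpha+|z_n|^2\beta=1$ gives
\[
\det(I-t\mathcal T_0)=|1-t\bar z_n^2\beta|^2-t^2m_*^4\alpha^2\ge(1-t)^2+4t\beta({\rm Im}\,z_n)^2\ge c .
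\]
So the solution $\mathcal T_0(I-t\mathcal T_0)^{-1}$ of the Riccati equation is bounded. The argument used for $y$ in Proposition~\ref{prop:flow} now shows that w.v.h.p.\ $\|\mathcal T\|\le C+N^{-1/6}/\eta$ at all times. We add this bound to the stopping rule, so that $\int|T|\,dt\le C$.

For $r$, all errors except those from jumps are proportional to $r$. The terms that act on one of the two factors are covered by \eqref{eq:AG} and \eqref{eq:realSR}, with $S=\tilde R$ or $S=R$. The mixed terms with two holomorphic derivatives are at most
\[
Cn^{-2}\|R\tilde G\|_2\|\tilde RG\|_2\le\frac{Cr}{K\eta},
\]
by \eqref{eq:ward}. Hence $\A r\le(2|T|+CN^{-1/5}/\eta)\,r+C\sigma/\eta^2$. The coefficient of $r$ has bounded integral, so $\E r\le C(1+\sigma/\eta_1)$ for the stopped process at time $1$. The flow is not stopped w.v.h.p., and $r\le\eta_1^{-2}$ in any case.
\end{proof}

\subsection{Removing the Gaussian component}

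\begin{lemma}\label{lem:lindeberg}
Let $\mathcal X$ be either $S_{\eta_\circ}(f)$ or $\Phi_{2\eta_\circ}(\zeta)-\Phi_{\eta_\circ}(\zeta)$, for fixed $f$ and $\zeta$. Let $g:\R\to\R$ be bounded with three bounded derivatives. If $\xi$ is large enough, then
\[
\E g(\mathcal X(M_1^1))-\E g(\mathcal X(M_1^{t_1}))\to0 .
\]
\end{lemma}

\begin{proof}
The derivative of $\E g(\mathcal X(M_1^u))$ in $u$ is the expected difference between the jump generator at time $u$ and the Brownian generator, applied to $g\circ\mathcal X$ at $M_1^u$. The interval $[t_1,1]$ has length $K_0/n$.

Let $\eta\in\{\eta_\circ,2\eta_\circ\}$ and $\eta_*=k/n$. The resolvent identity gives $\G(\eta)=\G(\eta_*)+(\eta_*-\eta)\G(\eta)\G(\eta_*)$. Moreover $|\G(\eta)v|\le(\eta_*/\eta)|\G(\eta_*)v|$ for every vector $v$. By Corollary~\ref{cor:square}, w.v.h.p.\ and for all $|\zeta|\le\rho$,
\[
\max_{\mu,\nu}|\G_{\mu\nu}(\eta)|\le\Lambda:=C\eta_*/\eta_\circ,\qquad \|G(\eta)\|_2^2\le Cn\eta_*/\eta_\circ^2 .
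\]
Here $\Lambda$ is polylogarithmic, so $\sigma\Lambda\to0$ for large $\xi$. The first three derivatives of $g\circ\mathcal X$ in one entry are then $O(\Lambda^3)$ throughout a jump. On the exceptional event they are at most $n^C$, which is negligible. By \eqref{eq:rates}, the jump generator differs from the real Brownian one by $O(n\sigma\Lambda^3)$. The total contribution is $O(K_0\sigma\Lambda^3)=o(1)$. This finishes the proof when $\mathbb F=\R$.

When $\mathbb F=\C$, we must also bound $(2n)^{-1}\sum(\partial_{ij}^2+\bar\partial_{ij}^2)(g\circ\mathcal X)$. We have $\partial_{ij}\Phi_\eta=G_{ji}$ and $\partial_{ij}^2\Phi_\eta=-G_{ji}^2$. So it suffices to show that
\begin{equation}\label{eq:goal}
K_0n^{-2}\,\E|\Tr G(\eta)\tilde G(\tilde\eta)^*|\to0,\qquad \eta,\tilde\eta\in\{\eta_\circ,2\eta_\circ\},
\end{equation}
uniformly in $u,\zeta,\zeta'$, where $G$ and $\tilde G$ correspond to $M_1^u(\zeta)$ and $\overline{M_1^u(\zeta')}$.

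The singular value decomposition gives $G(\eta)=G(\eta_1)+R(\eta_1)Q$ with $\|Q\|\le\eta_1/\eta_\circ$. By Corollary~\ref{cor:square}, w.v.h.p.\ $\Tr R(\eta_1)\le Cn$ and $\|G(\eta_1)\|_2^2\le Cn/\eta_1$. By Cauchy--Schwarz, the term $G(\eta_1)$ contributes at most
\[
CK_0(n\eta_\circ)^{-1}(\eta_*/\eta_1)^{1/2}
\]
to \eqref{eq:goal}. We choose $A_1$ so large that this tends to zero.

For the other term, $\tilde G(\tilde\eta)\tilde G(\tilde\eta)^*\le\tilde R(\tilde\eta)/\tilde\eta\le\eta_1\tilde R(\eta_1)/\eta_\circ^2$. Hence
\[
|\Tr R(\eta_1)Q\tilde G^*|\le\|R(\eta_1)^{1/2}Q\|_2\,\|\tilde G^*R(\eta_1)^{1/2}\|_2
\le C\Big(\frac{\eta_1}{\eta_\circ}\Big)^2\frac n{\eta_1}\Big(\frac{\eta_1}n\Tr R(\eta_1)\tilde R(\eta_1)\Big)^{1/2}.
\]
By Lemma~\ref{lem:conj}, this contributes at most $\ell^C(\eta_1+\sigma)^{1/2}$ to \eqref{eq:goal}. We choose $\xi$ last, so that this tends to zero.
\end{proof}

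\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:lsv}]
We now work with the pencil $M_1^1$ of the graph. By Proposition~\ref{prop:gauss} and Lemma~\ref{lem:lindeberg}, $S_{\eta_\circ}(f)$ converges in distribution to $\Gin_{\mathbb F}(f)$ for every real $f\in C_c^\infty(\C)$. Also, for each $\zeta$,
\[
\Phi_{2\eta_\circ}(\zeta)-\Phi_{\eta_\circ}(\zeta)=\sum_j\log\frac{4\eta_\circ^2+s_j^2}{\eta_\circ^2+s_j^2}\longrightarrow0
\]
in probability, where the $s_j$ are the singular values of $M_1^1(\zeta)$.

When this sum is less than $\log(5/2)$, every $s_j$ exceeds $\eta_\circ$. Taking $\zeta=0$ proves Corollary~\ref{cor:lsv}, because the weights are bounded below. For $s>\eta_\circ$, the quantity $\log(1+\eta_\circ^2/s^2)$ is at most a constant times the corresponding summand. Therefore
\[
g_n:=\Phi_{\eta_\circ}-\Phi_0\ge0
\]
tends to zero in probability at each $\zeta$. By Fubini's theorem, it tends to zero in measure on every disk, in probability.

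We upgrade this to convergence in $L^1_{\rm loc}$. The function $\Phi_{\eta_\circ}$ is subharmonic, because $\kappa\ge0$. Its Riesz mass on a disk $\mathbb D$ is tight, because $S_{\eta_\circ}(f)$ is tight for every $f$. Let $u_n$ be the logarithmic potential of the restriction of its Riesz measure to $\mathbb D$. Then $u_n-g_n$ differs from $\Phi_0$ by a harmonic function. So $u_n-g_n$ is subharmonic on $\mathbb D$ and at most $u_n$.

Consider any deterministic sequence of realizations along which the mass is bounded and $g_n\to0$ in measure. The functions $u_n$ are uniformly bounded above, and a subsequence converges in $L^1(\mathbb D)$ to some $u$. Along it, $u_n-g_n\to u$ in measure. A sequence of subharmonic functions that is bounded above either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Hor}. The first alternative is excluded. So $u_n-g_n\to u$ in $L^1_{\rm loc}(\mathbb D)$, and $g_n\to0$ in $L^1_{\rm loc}(\mathbb D)$ along the sequence.

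Together with the tightness of the mass, this shows that $g_n\to0$ in $L^1_{\rm loc}(\C)$, in probability. Hence $S_0(f)-S_{\eta_\circ}(f)\to0$ in probability. Since $S_0(f)=\Theta_n(f)$, the theorem follows.
\end{proof}

\end{document}
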